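\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}

\begin{document}
\title{Limit Behavior of Self-Attracting Brownian Motion\\ at the Mass Critical Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the partition function
\[
Z(\theta)=\E\exp\Big\{\theta\iint_{0<s<t<1}\big[R(B_t-B_s)-\E R(B_t-B_s)\big]\,ds\,dt\Big\},
\]
where $B$ is Brownian motion in $\R^d$ with generator $\Delta$, and the kernel is mass critical: $R=\delta_0$ if $d=2$, and $R(x)=|x|^{-2}$ if $d\ge3$. It is known that $Z(\theta)$ is finite for $0\le\theta<N^*$ and infinite for $\theta>N^*$, where $N^*$ is the mass of the associated Schr\"odinger or Hartree ground state. We settle the endpoint, which the theorem of Bass and Chen (2004) leaves undecided, by proving that $Z(N^*)=\infty$ for all $d\ge2$. In the plane we also determine the critical exponent: $Z(\theta)$ is comparable to $(N^*-\theta)^{-\nu}$, where $\nu=\frac32-\frac{N^*}{4\pi}\approx0.569$.
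\end{abstract}

\section{Introduction}
In 1969, Varadhan \cite{V} defined the renormalized self-intersection local time of planar Brownian motion, formally given by
\begin{equation}\label{beta}
\beta=\iint_{0<s<t<1}\big[R(B_t-B_s)-\E R(B_t-B_s)\big]\,ds\,dt
\end{equation}
with $R=\delta_0$. Weighting Wiener measure by $e^{\theta\beta}$, $\theta>0$, gives the self-attracting Edwards polymer, provided that $Z(\theta):=\E e^{\theta\beta}$ is finite. Le Gall \cite{LG} showed that this holds below a critical coupling and fails above it. Bass and Chen \cite{BC} identified that coupling through the sharp Gagliardo--Nirenberg constant. Chen and Rosen \cite{CR} developed the corresponding theory for Riesz kernels, including $R(x)=|x|^{-2}$ for $d\ge3$. The same threshold is the time at which the mean of the parabolic Anderson model explodes, see \cite{GX,CDOT,Ma}. These results determine exponential rates only. To the best of our knowledge, it has remained open whether $Z$ is finite at the critical coupling, and how it behaves nearby.

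The deterministic side of the threshold is better understood. Guo, Luo and Wang \cite{GLW} analyzed the Hartree energy with kernel $|x|^{-2}$ in a steep potential well. At the critical mass, rescaled ground states concentrate at no cost, and this rules out minimizers. Below the critical mass, the depth at which the well starts to bind is the infimum of a quotient, which they estimate by the sharp Gagliardo--Nirenberg inequality. Deep wells are then treated by rescaling around a concentration point. Similar objects appear in our analysis of \eqref{beta}. Concentrating ground states give the lower bound for $Z$, and the critical depth of a \emph{random} well gives the upper bound.

Throughout, $B$ starts at $0$ and has generator $\Delta$, and
\[
R=\delta_0,\ \ c_2=\frac1{4\pi}\ \ \text{if }d=2;\qquad R(x)=|x|^{-2},\ \ c_d=\frac1{2(d-2)}\ \ \text{if }d\ge3 .
\]
Thus $\E R(B_t)=c_d/t$, and $\hat R(\eta)$ is a positive multiple of $|\eta|^{2-d}$. Fix a radial function $0\le\varphi\in C_c^\infty(\{|x|<1\})$ of integral one, and put $\varphi_\eps=\eps^{-d}\varphi(\cdot/\eps)$ and $R_\eps=R*\varphi_\eps*\varphi_\eps$. Let $\beta_\eps$ be \eqref{beta} with $R_\eps$ in place of $R$. Then $\beta$ is the $L^2$ limit of $\beta_\eps$ as $\eps\to0$, see Lemma \ref{lem21}.

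To state the results, let $Q$ be a positive radial ground state of
\begin{equation}\label{Q}
-\Delta Q+Q=(R*Q^2)Q\ \ \text{in }\R^d,\qquad N^*:=\|Q\|_2^2,
\end{equation}
and write $D(f)=\int(R*f)f\,dx$. We recall from \cite{W1,MV,GLW} that $Q$ is smooth and decays exponentially, that
\begin{equation}\label{poh}
\|\nabla Q\|_2^2=N^*,\qquad D(Q^2)=2N^*,
\end{equation}
and that $Q$ attains equality in the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
D(u^2)\le\frac2{N^*}\|\nabla u\|_2^2\|u\|_2^2,\qquad u\in H^1(\R^d).
\end{equation}
In this normalization, the critical coupling of \cite{BC,CR} is $\theta=N^*$. Our first theorem decides the endpoint.

\begin{thm}\label{thm1}
Let $d\ge2$ and $\nu_d:=\frac{d+1}2-c_dN^*$. Then $\nu_d\ge\frac12$, and we have
\begin{enumerate}
\item[\rm(i).] $Z(\theta)=\infty$ for every $\theta\ge N^*$, including $\theta=N^*$.
\item[\rm(ii).] There is $c>0$ such that $Z(\theta)\ge c\,(N^*-\theta)^{-\nu_d}$ for $0\le\theta<N^*$.
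\end{enumerate}
\end{thm}

For standard planar Brownian motion the renormalized local time is $\beta_1=2\beta$, and the constant of \cite{BC} is $\gamma_\beta=N^*/2\approx5.850$. Theorem \ref{thm1} therefore says that $\E e^{\gamma_\beta\beta_1}=\infty$: the polymer measure does not exist at the critical coupling. The answer is not dictated by criticality alone. For example, the mass critical Gibbs measure on the circle is normalizable at its threshold \cite{OST}; see \cite{BSS} for the endpoint of a $\Phi^3$ model.

Our second theorem shows that the lower bound is sharp in the plane. We write $f\asymp g$ if $f/g$ lies between two positive constants.

\begin{thm}\label{thm2}
Let $d=2$ and $\nu=\frac32-\frac{N^*}{4\pi}$. Then
\begin{equation}\label{main}
Z(\theta)\asymp(N^*-\theta)^{-\nu}\qquad\text{for }0\le\theta<N^*.
\end{equation}
Moreover,
\begin{equation}\label{main2}
\E\big[e^{N^*\beta};\,\beta\le x\big]\asymp x^{\nu}\ \ \text{as }x\to\infty,\qquad
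\frac{Z'(\theta)}{Z(\theta)}\asymp\frac1{N^*-\theta}\ \ \text{as }\theta\nearrow N^*.
\end{equation}
\end{thm}

Since $N^*\approx11.701$, we have $\nu\approx0.569$. This is the power that appears in the nonrigorous instanton computation of Br\'ezin and Parisi \cite{BP} for the density of states in a planar white noise potential. The rigorous spectral results in \cite{CZ,Ma,HsL} identify the exponential rate. For $d\ge3$ we do not prove an upper bound matching Theorem \ref{thm1}(ii); the recent uniqueness and stability theorem of Gu and Yang \cite{GY} would be a natural ingredient for it.

The main difficulty is that the exponential terms cancel at $\theta=N^*$, so every power has to be tracked. For paths confined to the length $T^{-1/2}$, the renormalization costs a factor $T^{-c_dN^*}$, while translations and dilations of $Q$ supply a factor $T^{(d+1)/2}$. We capture the latter by estimating the $d+1$ parameters from the path, in the spirit of the information bounds of \cite{CB}. For the upper bound, we combine a quotient resembling that of \cite{GLW} with a stability estimate of Bianchi--Egnell type \cite{BE,CFL}, the exponential transform of Hairer and Labb\'e \cite{HL}, and Gaussian isoperimetry \cite{Bo} applied to a renormalized noise as in \cite{FO}. Folding the path onto a torus goes back to \cite{DV}, and summing over a fine grid of centers is classical for Gaussian extremes \cite{P}.

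Theorem \ref{thm1} is proved in Section 2. Section 3 estimates the critical depth of a white noise well and then derives Theorem \ref{thm2}.

\section{Divergence at the Critical Coupling}
In this section $d\ge2$, and constants depend only on $d$ and $Q$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$. Since $0\le\hat R_\eps\le\hat R$, we have
\begin{equation}\label{r}
r_\eps(t):=\E R_\eps(B_t)=\int\hat R_\eps(\eta)e^{-t|\eta|^2}\frac{d\eta}{(2\pi)^d}\in\Big[0,\frac{c_d}t\Big],\qquad \lim_{\eps\to0}r_\eps(t)=\frac{c_d}t .
\end{equation}
The first part of the next lemma is Varadhan's classical argument.

\begin{lem}\label{lem21}
The variables $\beta_\eps$ converge in $L^2$ to a limit $\beta$ that does not depend on $\varphi$. Moreover, $c_dN^*\le d/2$.
\end{lem}

\noindent{\bf Proof.}
Let $B'$ be an independent copy of $B$, and put $\alpha_\eps=\int_0^1\!\int_0^1R_\eps(B_s-B'_t)\,ds\,dt$. Then
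\[
\E\,\alpha_\eps\alpha_{\eps'}=(2\pi)^{-2d}\iint\hat R_\eps(\eta_1)\hat R_{\eps'}(\eta_2)K(\eta_1,\eta_2)^2\,d\eta_1d\eta_2,
\]
where
\[
0\le K=\int_0^1\!\!\int_0^1\E e^{i\eta_1\cdot B_s+i\eta_2\cdot B_t}\,ds\,dt\le C\langle\eta_1+\eta_2\rangle^{-2}\big(\langle\eta_1\rangle^{-2}+\langle\eta_2\rangle^{-2}\big).
\]
As $\sup_{\eta'}\int\hat R(\eta)\langle\eta+\eta'\rangle^{-4}d\eta<\infty$, the family $\alpha_\eps$ is bounded in $L^2$ and converges there, by dominated convergence, to a limit independent of $\varphi$. Now split $\{0<s<t<1\}$ into dyadic squares, with $2^{n-1}$ squares of side $2^{-n}$ touching the diagonal for each $n\ge1$. For fixed $n$, the integrals of $R_\eps(B_t-B_s)$ over these squares are independent copies of $2^{-n}\alpha_{2^{n/2}\eps}$. Their centered sum converges in $L^2$ and has norm at most $C2^{-n/2}$. This proves the first assertion.

Next let $u^2$ be the density of $B_1$. Then $\|u\|_2=1$, $\|\nabla u\|_2^2=d/8$ and $D(u^2)=\E R(B_2)=c_d/2$. Hence \eqref{GN} gives $c_dN^*\le d/2$.
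\qed

\medskip
We confine the path in the steep wells generated by $Q$. The function $V=R*Q^2$ is bounded and vanishes at infinity. For $\lam>0$, set
\[
\psi_\lam(x)=(N^*)^{-1/2}\lam^{d/2}Q(\lam x),\qquad V_\lam(x)=\lam^2V(\lam x).
\]
By \eqref{Q} and \eqref{poh},
\begin{equation}\label{psi}
(-\Delta+\lam^2-V_\lam)\psi_\lam=0,\quad\|\psi_\lam\|_2=1,\quad\int V_\lam\psi_\lam^2=2\lam^2,\quad D(\psi_\lam^2)=\frac{2\lam^2}{N^*}.
\end{equation}
Write $X_t=x+B_t$, and define a probability measure on pairs $(x,B)$ by
\begin{equation}\label{Pl}
d\PP_\lam=\psi_\lam(X_0)\psi_\lam(X_1)\exp\Big\{\int_0^1\big(V_\lam(X_s)-\lam^2\big)ds\Big\}\,dx\,d\PP(B).
\end{equation}
By the Feynman--Kac formula, $X$ is a stationary reversible Markov process under $\PP_\lam$. Its invariant density is $\psi_\lam^2$, and its Dirichlet form is $\int|\nabla F|^2\psi_\lam^2$. The operator $-\Delta+1-V$ has essential spectrum $[1,\infty)$ and the simple lowest eigenvalue $0$. Hence $X$ has a spectral gap $\gamma\lam^2$ with $\gamma>0$ independent of $\lam$, and
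\begin{equation}\label{gap}
\operatorname{Var}_\lam\Big(\int_0^1F(X_s)\,ds\Big)\le\frac2{\gamma\lam^2}\int F^2\psi_\lam^2\,dx .
\end{equation}

\begin{lem}\label{lem22}
If $T\ge1$ and $\lam^2\le T$, then $\beta\in L^1(\PP_\lam)$ and
\[
\E_\lam\beta\ge\frac{\lam^2-2}{N^*}-c_d\log T .
\]
\end{lem}

\noindent{\bf Proof.}
By the Cauchy--Schwarz inequality in $x$, the law of $B$ under $\PP_\lam$ has density at most $e^{T\|V\|_\infty}$ with respect to $\PP$. Hence $\beta_\eps\to\beta$ in $L^1(\PP_\lam)$.

Let $m_\eta$ be the spectral measure of the function $e^{i\eta\cdot x}$ for the nonnegative generator of $X$. It is a probability measure on $[0,\infty)$ with mean $\int|\nabla e^{i\eta\cdot x}|^2\psi_\lam^2=|\eta|^2$. It has an atom of mass $|\widehat{\psi_\lam^2}(\eta)|^2$ at $0$. Using Jensen's inequality for the first of the two bounds, we get
\[
\E_\lam e^{i\eta\cdot(X_t-X_0)}=\int e^{-ts}\,dm_\eta(s)\ge\max\big\{e^{-t|\eta|^2},\,|\widehat{\psi_\lam^2}(\eta)|^2\big\}.
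\]
Integrating against $\hat R_\eps\ge0$ yields
\[
\E_\lam R_\eps(X_t-X_0)\ge\max\{r_\eps(t),D_\eps\},\qquad D_\eps:=\int(R_\eps*\psi_\lam^2)\psi_\lam^2\to\frac{2\lam^2}{N^*}.
\]
We use the first bound for $t<1/T$ and the second for $t\ge1/T$. By stationarity and \eqref{r},
\[
\E_\lam\beta_\eps=\int_0^1(1-t)\big[\E_\lam R_\eps(X_t-X_0)-r_\eps(t)\big]dt\ge\frac12\Big(1-\frac1T\Big)^2D_\eps-c_d\log T .
\]
The lemma follows on letting $\eps\to0$.
\qed

\medskip
The position $x$ and the scale $\lam$ can be read off from $B$ alone. For $T\ge1$, introduce the parameter $p=(y,z)=(\sqrt T\,x,\,T/\lam^2)\in\R^{d+1}$. Put $\bar B=\int_0^1B_s\,ds$ and $m=\int|x|^2\psi_1^2\,dx$, and define
\[
\hat p(B)=(\hat y,\hat z)=\Big(-\sqrt T\,\bar B,\ \frac Tm\int_0^1|B_s-\bar B|^2ds\Big).
\]

\begin{lem}\label{lem23}
If $T/2\le\lam^2\le T$, then $\E_\lam|p-\hat p(B)|\le CT^{-1/2}$.
\end{lem}

\noindent{\bf Proof.}
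With $\bar X=\int_0^1X_s\,ds$, we have
\[
y-\hat y=\sqrt T\,\bar X,\qquad \hat z-z=\frac Tm\Big(\int_0^1\big(|X_s|^2-m\lam^{-2}\big)ds-|\bar X|^2\Big).
\]
Since $\psi_\lam$ is radial, $\E_\lam\bar X=0$, and \eqref{gap} gives $\E_\lam|\bar X|^2\le C\lam^{-4}$. The last time integral has mean zero, and its variance is at most $C\lam^{-6}$ by \eqref{gap}. The claim follows.
\qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm1}.}
Lemma \ref{lem21} gives $\nu_d\ge\frac12$. Fix $0\le\theta\le N^*$ and $T\ge1$. Choose $z$ uniformly in $[1,2]$, put $\lam^2=T/z$, and sample $(x,B)$ from $\PP_\lam$. Let $\mathbf E$ denote the resulting expectation. The pair $(p,B)$ has the density
\[
G=\mathbf 1_{[1,2]}(z)\,T^{-d/2}\psi_\lam(X_0)\psi_\lam(X_1)\exp\Big\{\int_0^1\big(V_\lam(X_s)-\lam^2\big)ds\Big\}
\]
with respect to $dp\,d\PP$. Since $\|\psi_\lam\|_\infty^2\le CT^{d/2}$, the function $G$ is bounded, and \eqref{psi} gives $\mathbf E\log G\le\mathbf E\lam^2+C$.

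Let $K_T(p)=cT^{(d+1)/2}e^{-\sqrt T|p|}$, where $c$ is chosen so that $\int_{\R^{d+1}}K_T=1$. Then
\[
Z(\theta)=\iint e^{\theta\beta}K_T\big(p-\hat p(B)\big)\,dp\,d\PP\ge\mathbf E\Big[\frac{e^{\theta\beta}K_T(p-\hat p)}{G}\Big].
\]
By Jensen's inequality and Lemmas \ref{lem22} and \ref{lem23},
\begin{align*}
\log Z(\theta)&\ge\theta\,\mathbf E\beta+\frac{d+1}2\log T-\sqrt T\,\mathbf E|p-\hat p|-\mathbf E\lam^2-C\\
&\ge-\Big(1-\frac\theta{N^*}\Big)T+\nu_d\log T-C .
\end{align*}
For $\theta<N^*$, the choice $T=N^*/(N^*-\theta)$ proves (ii). For $\theta=N^*$, letting $T\to\infty$ gives $Z(N^*)=\infty$. Finally, $Z(\theta)\ge Z(N^*)^{\theta/N^*}$ for $\theta>N^*$, which completes (i).
\qed

\section{Limit Behavior of $Z(\theta)$ as $\theta\nearrow N^*$}
From now on $d=2$. We write $Q_a=Q(\cdot-a)$ and $\|v\|_{H^1}^2=\|\nabla v\|_2^2+\|v\|_2^2$. By \eqref{poh} and \eqref{GN},
\begin{equation}\label{sob}
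\|Q\|_{H^1}^2=\|Q\|_4^4=2N^*,\qquad\|v\|_{H^1}^2\ge2N^*\ \text{ whenever }\|v\|_4=\|Q\|_4 .
\end{equation}
We use two known facts \cite{K,W2}. The positive $H^1$ solution of \eqref{Q} is unique up to translations, and the kernel of $-\Delta+1-3Q^2$ is spanned by $\partial_1Q$ and $\partial_2Q$.

Let $\xi$ be white noise on $\R^2$ and $\xi_\eps=\varphi_\eps*\xi$. The renormalization constant at energy $T>0$ is
\[
\kappa_\eps(T)=\int_0^\infty e^{-Tt}r_\eps(t)\,dt=\int\frac{\hat\varphi(\eps\eta)^2}{T+|\eta|^2}\frac{d\eta}{(2\pi)^2}=\kappa_{\eps\sqrt T}(1).
\]
In analogy with \cite{GLW}, we define the critical depth of the well $\xi_\eps$ on $\Omega_0=(0,1)^2$ by
\begin{equation}\label{depth}
\lam^*_\eps(T)=\inf\frac{\|\nabla g\|_2^2+\big(T+\kappa_\eps(T)\big)\|g\|_2^2-bT\|g\|_1^2}{\int\xi_\eps g^2\,dx}.
\end{equation}
The infimum runs over $g\in H^1_0(\Omega_0)$ with positive denominator. The constant $b\in(0,\frac12]$ will be fixed in Lemma \ref{lem33}; note that the numerator is positive. The term $\|g\|_1^2$ will account for the free endpoint of the path. Our aim is to estimate $\PP(\lam^*_\eps(T)<1)$ up to a constant factor. All constants below are independent of $\eps$, of $T$ and of $\sigma:=T^{-1/2}$.

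\begin{lem}\label{lem31}
There is $c_0>0$ such that every $0\le v\in H^1(\R^2)$ with $\|v\|_4=\|Q\|_4$ satisfies
\[
\|v\|_{H^1}^2-2N^*\ge c_0\inf_{a\in\R^2}\|v-Q_a\|_{H^1}^2 .
\]
\end{lem}

\noindent{\bf Proof.}
We follow \cite{BE}. Otherwise there are $v_n$ whose distances $d_n>0$ to $\{Q_a\}$ satisfy $\|v_n\|_{H^1}^2-2N^*=o(d_n^2)$. Since $d_n^2\le2\|v_n\|_{H^1}^2+4N^*$, the sequence is minimizing for \eqref{sob}. Concentration-compactness \cite{Li} and uniqueness give $d_n\to0$. After a translation, $w=v_n-Q$ has norm $d_n$ and is $H^1$-orthogonal to $\partial_1Q$ and $\partial_2Q$. The constraint gives
\[
\langle Q,w\rangle_{H^1}=\int Q^3w=-\frac32\int Q^2w^2+O(d_n^3),
\]
and therefore
\[
\|v_n\|_{H^1}^2-2N^*=\|w\|_{H^1}^2-3\int Q^2w^2+O(d_n^3).
\]
The quadratic form on the right is a compact perturbation of $\|w\|_{H^1}^2$. By minimality it is nonnegative on the $H^1$-orthogonal complement of its eigenvector $Q$, and its kernel is spanned by the $\partial_jQ$. It is thus coercive on the complement of $Q,\partial_1Q,\partial_2Q$. As $\langle Q,w\rangle_{H^1}=O(d_n^2)$, the right side is at least $cd_n^2$ for large $n$, a contradiction.
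\qed

\medskip
We next describe a typical noise. Take a smooth partition of unity $\chi_j=\chi(\cdot-j)$, $j\in\mathbb Z^2$, with $\chi$ supported in the unit disc, and let $U_j=\{|x-j|<2\}$. For a tempered distribution $\zeta$, set
\[
Y_\zeta=(1-\Delta)^{-1}(\varphi_\eps*\zeta),\qquad W_\zeta=|\nabla Y_\zeta|^2-\kappa_\eps(1),\qquad\tau(\zeta)=\frac{\langle\zeta,e\rangle}{\|e\|_2},\quad e:=\varphi_\eps*Q^2 .
\]
For $h\in L^2$, let $h^\perp$ be the component of $h$ orthogonal to $e$.

\begin{lem}\label{lem32}
There is a constant $M$ with the following property. For every $\eps>0$ there is a compact set $\mathcal G\subset\mathcal S'(\R^2)$ with $\PP(\xi\in\mathcal G)\ge\frac12$, all of whose elements satisfy
\[
|\tau(\zeta)|\le M,\qquad\|Y_\zeta\|_{C^{2/3}(U_j)}\le M\langle j\rangle^{1/4},\qquad\|\chi_jW_\zeta\|_{H^{-1/2}}\le M\langle j\rangle^{1/2}\quad(j\in\mathbb Z^2).
\]
\end{lem}

\noindent{\bf Proof.}
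The variable $\tau(\xi)$ is standard Gaussian. The stationary Gaussian field $Y_\xi$ has spectral density at most $C\langle\eta\rangle^{-4}$, so $\E|Y_\xi(x)-Y_\xi(x')|^2\le C|x-x'|^{3/2}$. By Kolmogorov's criterion, all moments of $\|Y_\xi\|_{C^{2/3}(U_0)}$ are bounded uniformly in $\eps$.

Next, $|\E W_\xi|\le C\int\langle\eta\rangle^{-4}d\eta$. The stationary field $W_\xi-\E W_\xi$ belongs to the second Wiener chaos, and its spectral density is at most $C\langle\cdot\rangle^{-2}*\langle\cdot\rangle^{-2}\le C\langle\eta\rangle^{-3/2}$. Hence $\E\|\chi W_\xi\|_{H^{-1/2}}^2\le C$, and hypercontractivity bounds all higher moments.

By stationarity and Markov's inequality with twelfth moments, one of the stated bounds fails with probability at most $CM^{-12}\sum_j\langle j\rangle^{-3}$. This is below $\frac14$ for large $M$. Inner regularity provides $\mathcal G$.
\qed

\medskip
Let $\Omega$ be an open square of side $1/\sigma$. Let $\Gamma\subset\bar\Omega$ be a finite set that comes within $2\sigma$ of every point of $\bar\Omega$. For $0\le g\in H^1_0(\Omega)\setminus\{0\}$, put $\tilde g=g\|Q\|_4/\|g\|_4$. We call $a\in\Gamma$ a \emph{center} of $g$ if it minimizes $\|\tilde g-Q_a\|_4$ over $\Gamma$. The following deterministic estimate is the core of the proof.

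\begin{lem}\label{lem33}
There are constants $b,c_*\in(0,\frac12]$ and $\sigma_0,C_*>0$ such that the following holds for $\sigma\le\sigma_0$ and $\eps>0$. Let $\xi=\zeta+h$ with $\zeta\in\mathcal G$ and $h\in L^2(\R^2)$. Suppose that $0\le g\in H^1_0(\Omega)$ has center $0\in\Gamma$ and satisfies
\begin{equation}\label{bind}
\|g\|_{H^1}^2+\sigma^2\kappa_\eps(1)\|g\|_2^2-b\sigma^2\|g\|_1^2<\sigma\int\xi_\eps g^2\,dx .
\end{equation}
Then
\begin{equation}\label{cost}
\tau(\xi)^2+(1-c_*)\|h^\perp\|_2^2\ge2N^*\sigma^{-2}-C_* .
\end{equation}
\end{lem}

\noindent{\bf Proof.}
We have $\tau(\xi)^2\ge\frac12\tau(h)^2-M^2$ and $\|h\|_2^2=\tau(h)^2+\|h^\perp\|_2^2$. So \eqref{cost} is immediate if $\|\sigma h\|_2^2>4N^*$, and we assume the contrary. Set
\[
Y=\sigma Y_\zeta,\qquad W=\sigma^2W_\zeta,\qquad f=\sigma\varphi_\eps*h,\qquad k=f-Q^2,\qquad\omega=\langle x\rangle^{1/4}.
\]
Then $\|f\|_2\le C$ and $|Y|\le C\sigma\omega$ in $\R^2$. Since $0\in\bar\Omega$, we also have $\|Y\|_{C^{2/3}(U_j)}\le C\sigma^{3/4}$ whenever $U_j$ meets $\Omega$.

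Write $g=e^Yv$, and multiply $g$ by a constant so that $\|v\|_4=\|Q\|_4$. Let $w=v-Q$ and $n=\|w\|_{H^1}$. Because $v$ vanishes outside $\Omega$, and $\omega\le C\sigma^{-1/4}$ in $\Omega$,
\begin{equation}\label{wt}
\|\omega\nabla v\|_2+\|\omega v\|_2+\|\omega v\|_4\le C(1+\sigma^{-1/4}n).
\end{equation}

\smallskip
(1). We first prove that, for small $\sigma$ and some $c_1>0$ independent of $b$,
\begin{equation}\label{st}
\|v\|_{H^1}^2-2N^*\ge c_1n^2-C\sigma^2 .
\end{equation}
Lemma \ref{lem31} provides $a'\in\R^2$ with $\|v-Q_{a'}\|_{H^1}^2\le C(\|v\|_{H^1}^2-2N^*)$. We claim that some $a\in\Gamma$ satisfies
\begin{equation}\label{net}
\|v-Q_a\|_{H^1}^2\le C\big(\|v\|_{H^1}^2-2N^*\big)+C\sigma^2 .
\end{equation}
If $a'\in\bar\Omega$, take the point of $\Gamma$ nearest to $a'$. Otherwise $v$ vanishes on a half-plane whose boundary contains $a'$. Then $\|v-Q_{a'}\|_{H^1}^2\ge N^*$, and any $a\in\Gamma$ will do.

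By \eqref{wt}, $\|\tilde g-v\|_4\le2\|g-v\|_4\le C\sigma+C\sigma^{3/4}n$. Since $0$ is a center,
\[
\|Q-Q_a\|_4\le2\|\tilde g-Q_a\|_4\le C\|v-Q_a\|_{H^1}+C\sigma+C\sigma^{3/4}n .
\]
Both $\|Q-Q_a\|_4$ and $\|Q-Q_a\|_{H^1}$ are comparable to $\min\{|a|,1\}$. Hence $n\le C\|v-Q_a\|_{H^1}+C\sigma$ for small $\sigma$, and \eqref{st} follows from \eqref{net}. We now fix $b=\min\{c_1/8,1/2\}$.

\smallskip
(2). We have $\sigma\xi_\eps=f+(1-\Delta)Y$. An integration by parts turns \eqref{bind} into
\begin{equation}\label{tr}
\int e^{2Y}\big(|\nabla v|^2+(1-f-Y)v^2\big)<\int e^{2Y}Wv^2+b\sigma^2\|g\|_1^2 .
\end{equation}
In the plane, $\|F^2\|_{H^{1/2}}\le C\|F^2\|_{W^{1,4/3}}\le C\|F\|_{H^1}^2$, and multiplication by a $C^{2/3}$ function is bounded on $H^{1/2}$. Thus Lemma \ref{lem32} and \eqref{wt} give
\[
\Big|\int e^{2Y}Wv^2\Big|\le C\sum_j\|\chi_jW\|_{H^{-1/2}}\|v\|_{H^1(U_j)}^2\le C\sigma^2+C\sigma^{3/2}n^2 .
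\]
Also $\|v\|_1\le\|Q\|_1+n/\sigma$, and $e^{2Y}\le2$ in $\Omega$. So $b\sigma^2\|g\|_1^2\le C\sigma^2+4bn^2$.

Expanding $e^{2Y}$ and using \eqref{wt}, we see that the left side of \eqref{tr} equals
\[
\|v\|_{H^1}^2-\int fv^2+\int Y\big(2|\nabla v|^2+v^2-2fv^2\big)+O(\sigma^2+\sigma^{3/2}n^2).
\]
Equation \eqref{Q} implies $2|\nabla Q|^2+Q^2-2Q^4=(\Delta-1)Q^2$. Therefore the term linear in $Y$ equals
\[
-\sigma\langle\zeta,e\rangle+\int Y\Big(2\nabla w\cdot\nabla(v+Q)+(1-2Q^2)w(v+Q)-2kv^2\Big).
\]
By \eqref{wt}, the last integral is at most $C\sigma(n+\|k\|_2)(1+\sigma^{-1/4}n)$ in absolute value. Collecting these estimates, we obtain
\begin{equation}\label{ex}
\|v\|_{H^1}^2-\int fv^2-\sigma\langle\zeta,e\rangle\le4bn^2+C\sigma^2+C\sigma\big(n+\|k\|_2\big)+C\sigma^{3/4}\big(n^2+\|k\|_2^2\big).
\end{equation}

\smallskip
(3). Define $J=\|\sigma h\|_2^2-2\int fv^2+2N^*$. Convolution with $\varphi_\eps$ is a symmetric contraction on $L^2$, and $\|v^2\|_2^2=2N^*$. Hence
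\[
J\ge\|f-v^2\|_2^2\qquad\text{and}\qquad J\ge\|\sigma h-\varphi_\eps*v^2\|_2^2 .
\]
Since $\|v^2-Q^2\|_2\le Cn$, it follows that
\begin{equation}\label{J}
\|k\|_2+\|\sigma h-e\|_2\le2\sqrt J+Cn .
\end{equation}
Moreover,
\[
\|v\|_{H^1}^2-\int fv^2=\big(\|v\|_{H^1}^2-2N^*\big)+\frac J2+N^*-\frac12\|\sigma h\|_2^2 .
\]
Insert this identity, \eqref{st} and \eqref{J} into \eqref{ex}. As $4b\le c_1/2$, Young's inequality gives, for small $\sigma$,
\[
\frac{c_1}4n^2+\frac J4+N^*-\frac12\|\sigma h\|_2^2-\sigma\langle\zeta,e\rangle\le C\sigma^2 .
\]
Put $t=\tau(h)$ and $t_*=\|e\|_2/\sigma$. Using \eqref{J} again and dividing by $\sigma^2/2$, we find $c_*\in(0,\frac12]$ such that
\[
t^2+\|h^\perp\|_2^2+2t_*\tau(\zeta)\ge2N^*\sigma^{-2}+c_*\big((t-t_*)^2+\|h^\perp\|_2^2\big)-C .
\]
Finally,
\[
\tau(\xi)^2=(t+\tau(\zeta))^2\ge t^2+2t_*\tau(\zeta)-2M|t-t_*|,
\]
and $2M|t-t_*|\le c_*(t-t_*)^2+M^2/c_*$. This proves \eqref{cost}.
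\qed

\medskip
Gaussian isoperimetry converts Lemma \ref{lem33} into a tail bound.

\begin{prop}\label{prop34}
There are $T_0\ge1$ and $C>0$ such that
\[
\PP\big(\lam^*_\eps(T)<1\big)\le CT^{3/2}e^{-N^*T}\qquad\text{for all }T\ge T_0\text{ and }\eps>0 .
\]
\end{prop}

\noindent{\bf Proof.}
Rescale space by the factor $\sqrt T$, replace $g$ by $|g|$, and rename $\eps\sqrt T$ as $\eps$. The probability in question is then the probability that \eqref{bind} holds for some $0\le g\in H^1_0(\Omega)$, where $\Omega=(0,1/\sigma)^2$. Take $\Gamma=\sigma\mathbb Z^2\cap\bar\Omega$, which has at most $(T+1)^2$ points. Every such $g$ has a center. It therefore suffices to bound the contribution of each center by $CT^{-1/2}e^{-N^*T}$. By stationarity we may translate that center to $0$.

Define
\[
\varrho(\xi)=\inf\big\{\|h^\perp\|_2:\ h\in L^2(\R^2),\ \xi-h\in\mathcal G\big\}.
\]
This function is measurable, since the sets $\{\varrho<r\}$ are countable unions of compact sets. It is unchanged when a multiple of $e$ is added to $\xi$, so it is independent of the standard Gaussian variable $\tau(\xi)$. Borell's inequality \cite{Bo} states that a set of measure at least $\frac12$, enlarged by the Cameron--Martin ball of radius $r$, has measure at least $1-e^{-r^2/2}$. Hence $\PP(\varrho>r)\le e^{-r^2/2}$.

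By Lemma \ref{lem33}, the event with center $0$ implies
\[
\tau(\xi)^2\ge y-z,\qquad\text{where }y=2N^*T-C_*\text{ and }z=(1-c_*)\varrho^2 .
\]
Take $T_0$ so large that $y\ge N^*T$. For fixed $y,z\ge0$, the Gaussian tail bound gives
\[
\PP\big(\tau(\xi)^2\ge y-z\big)\le C\Big(\frac{1+z}{1+y}\Big)^{1/2}e^{(z-y)/2}.
\]
Since $c_*>0$, we have $\E[(1+z)^{1/2}e^{z/2}]\le C$. By independence, the event has probability at most $CT^{-1/2}e^{-N^*T}$, as required.
\qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm2}.}
The lower bound in \eqref{main} is Theorem \ref{thm1}(ii). For the upper bound, Jensen's inequality allows us to assume $N^*/2\le\theta<N^*$.

\smallskip
(1). Let $\eps<\frac12$, and let $\xi_\eps$ now denote mollified white noise on the torus $\mathbb T=(\R/2\mathbb Z)^2$. Its covariance is $\sum_jR_\eps(x+2j)\ge R_\eps(x)$, and on every unit square it has the law of the planar field. Put $H=\Delta+\xi_\eps-\kappa_\eps(1)$ on $L^2(\mathbb T)$. The Feynman--Kac formula gives
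\[
\E\langle1,e^{\theta H}1\rangle\ge4\,\E\exp\Big\{\iint_{0<s<t<\theta}R_\eps(B_t-B_s)\,ds\,dt-\theta\kappa_\eps(1)\Big\}.
\]
By scaling, the double integral minus its mean has the law of $\theta\beta_{\eps/\sqrt\theta}$. By \eqref{r}, this mean differs from $\theta\kappa_\eps(1)$ by at most
\[
\int_0^\infty\big|\theta e^{-t}-(\theta-t)_+\big|\frac{dt}{4\pi t}\le C .
\]
Fatou's lemma therefore yields
\begin{equation}\label{fat}
Z(\theta)\le C\limsup_{\eps\to0}\E\langle1,e^{\theta H}1\rangle .
\end{equation}
Let $\mu(E)=\|\mathbf 1_{[E,\infty)}(H)1\|_2^2\le4$. For any $E_0$, the spectral theorem gives
\begin{equation}\label{spec}
\langle1,e^{\theta H}1\rangle\le4e^{\theta E_0}+\theta\int_{E_0}^\infty e^{\theta E}\mu(E)\,dE .
\end{equation}

\smallskip
(2). Choose smooth functions $\phi_1,\dots,\phi_\ell\ge0$ on $\mathbb T$ with $\sum\phi_i^2=1$, each supported in an open unit square $\Omega_i$. Let $C_1=\|\sum|\nabla\phi_i|^2\|_\infty$ and $E_0=T_0+C_1$. Fix $E\ge E_0$, put $A=b(E-C_1)$, and define
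\[
\Lambda_i=\sup\big\{\langle g,Hg\rangle+A\|g\|_1^2:\ g\in C_c^\infty(\Omega_i),\ \|g\|_2=1\big\}.
\]
Let $g$ be smooth on $\mathbb T$ with $\|g\|_2=1$. The IMS localization formula and the inequality $\|g\|_1^2\le\ell\sum_i\|\phi_ig\|_1^2$ give
\[
\langle g,Hg\rangle+\frac A\ell\|g\|_1^2\le\max_i\Lambda_i+C_1 .
\]
If $\mu(E)>0$, apply this to $g=\mu(E)^{-1/2}\mathbf 1_{[E,\infty)}(H)1$. This function satisfies $\langle g,Hg\rangle\ge E$ and $\|g\|_1^2\ge\langle1,g\rangle^2=\mu(E)$. Consequently,
\begin{equation}\label{mu}
\E\mu(E)\le\frac\ell A\sum_i\E(\Lambda_i+C_1-E)_+=\frac\ell A\sum_i\int_{E-C_1}^\infty\PP(\Lambda_i>s)\,ds .
\end{equation}

For $s\ge1$, set
\[
\delta_\eps(s)=\kappa_\eps(1)-\kappa_\eps(s)=\int_0^\infty(e^{-t}-e^{-st})r_\eps(t)\,dt .
\]
This function increases with $s$. By \eqref{r}, it lies in $[0,\frac1{4\pi}\log s]$ and tends to $\frac1{4\pi}\log s$ as $\eps\to0$. Given $s\ge E-C_1$, let $T=s+\delta_\eps(s)\in[s,2s]$. Then $T+\kappa_\eps(T)\le s+\kappa_\eps(1)$ and $A\le bT$. Hence $\Lambda_i>s$ forces the critical depth \eqref{depth} of the square $\Omega_i$ to be less than one. Proposition \ref{prop34} gives
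\[
\PP(\Lambda_i>s)\le Cs^{3/2}e^{-N^*s-N^*\delta_\eps(s)},
\]
and \eqref{mu} becomes
\[
\E\mu(E)\le CE^{1/2}e^{-N^*E-N^*\delta_\eps(E-C_1)} .
\]
Insert this into \eqref{spec} and \eqref{fat}. Since $\theta<N^*$, dominated convergence applies, and
\[
Z(\theta)\le C+C\int_{E_0}^\infty E^{\frac12-\frac{N^*}{4\pi}}e^{-(N^*-\theta)E}\,dE\le C(N^*-\theta)^{-\nu}.
\]
The last step uses $\nu>0$. This proves \eqref{main}.

\smallskip
(3). It remains to derive \eqref{main2}. Let $U(x)=\E[e^{N^*\beta};\beta\le x]$. For large $x$, we have $U(x)\le3Z(N^*-1/x)\le Cx^\nu$. Conversely, split the expectation according to $\beta\le0$, $0<\beta\le x$ and $\beta>x$. For $K>0$ and $x\ge K/N^*$, this gives
\[
Z\Big(N^*-\frac Kx\Big)\le1+U(x)+e^{-K/2}Z\Big(N^*-\frac K{2x}\Big).
\]
By \eqref{main}, the last term is at most half of the left side when $K$ is a large constant. Hence $U(x)\ge cx^\nu$ for large $x$.

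Finally, $\log Z$ is convex, and $\log Z(N^*-\delta)=\nu\log(1/\delta)+O(1)$. Comparing $(\log Z)'(N^*-\delta)$ with the chords over $[N^*-K\delta,N^*-\delta]$ and $[N^*-\delta,N^*-\delta/2]$, we get
\[
\frac{\nu\log K-C}{(K-1)\delta}\le\frac{Z'(N^*-\delta)}{Z(N^*-\delta)}\le\frac C\delta\qquad\text{for }K>1,\ K\delta\le N^* .
\]
A large fixed $K$ gives the second relation in \eqref{main2}.
\qed

\end{document}
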